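# Gaussian components and non-Gaussian scaling limits of gradient fields with nonconvex potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ergodic gradient Gibbs measures for smooth finite-range potentials, with no assumption on convexity, temperature or tilt. Every scaling limit in the usual normalization is shown to be the sum of a Gaussian free field and an independent remainder. The stiffness of the free field is given by a variational formula. For log-mixtures of Gaussians, it follows that the corrector has a nondegenerate Gaussian component at every nonzero tilt. We then show that the field itself need not be asymptotically Gaussian. In $d\ge3$, one smooth bounded perturbation of the quadratic potential has, at every tilt, ergodic phases that scale to Hermite processes of every order and index. In $d=2$, a vector-valued model has a tail-trivial phase that scales to a linear image of the critical Ising magnetization field.

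## 1. Introduction

A gradient field is a random function $\phi$ on $\mathbb Z^d$, $d\ge2$, with formal law
$$
\frac1Z\,e^{-H(\phi)}\prod_x d\phi_x,\qquad H(\phi)=\sum_x U(\tau_x\phi),
$$
where $\tau_x$ is translation by $x$ and the potential $U$ depends on finitely many height differences. The main example is $U(\phi)=\sum_iV(\phi_{e_i}-\phi_0)$. Scalar fields describe interfaces and vector-valued fields describe elastic solids. The guiding conjecture of the subject is that such fields scale to a Gaussian free field (GFF).

For uniformly convex $V$ this was proved by Naddaf and Spencer [17] and, at all tilts, by Giacomin, Olla and Spohn [13]. For nonconvex potentials there are perturbative results at high temperature [10] and at low temperature [1]. Outside these regimes several phases may share one tilt, as Biskup and Kotecký [4] showed for potentials of the form
$$
V(\eta)=-\log\int\varrho(d\kappa)\,e^{-\kappa\eta^2/2},\tag{1.1}
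$$
with $\varrho$ compactly supported in $(0,\infty)$. Biskup and Spohn [5] proved that every ergodic *zero-tilt* phase of (1.1) nevertheless scales to a GFF. Buchholz, Cotar and Schweiger [6] recently extended this, again at zero tilt, to even potentials with bounded $V''$ and $V'(\eta)\ge c\eta$ for $\eta\ge0$. Both papers leave nonzero tilt open. The obstacle in [5] is that the field acquires a random mean, the corrector of a random conductance model, in an environment about which little beyond ergodicity is known.

The purpose of this paper is to separate the part of the conjecture that always holds from the part that can fail.

- **What always holds.** In every tempered ergodic phase, a GFF splits off as an independent summand (Theorem 2.1). For (1.1) this summand is strictly larger than the quenched fluctuations whenever the tilt is nonzero (Theorem 2.3).
- **What can fail.** The limit need not be Gaussian, even for smooth coercive potentials (Theorems 2.4 and 2.5). In the scalar example the surface tension is exactly quadratic.

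Non-Gaussian fluctuations were known for height functions with hard constraints, such as the stochastic six-vertex model [2]. We know of no earlier rigorous example with a smooth coercive potential. Our examples use many-body interactions, and we do not decide whether the remainder is Gaussian for the nearest-neighbor potentials (1.1).

The proof of Theorem 2.1 combines the slowly varying shifts of Mermin and Wagner [16] with Stein's characterization of the normal law [20]. The shifts are improved by local correctors, as in the variational formulas of [13, 17]. A related use of conditional centering appears in [9]. The scalar example hides a Widom–Rowlinson model [8, 19] in each lattice hyperplane. The vector example rests on a fact familiar from the physics of compressible magnets (see, e.g., [3]): in an isotropic elastic medium, dilatations have no long-range interaction.

Section 2 states the results. Section 3 extracts the Gaussian component. Sections 4 and 5 construct the two examples, and Section 6 discusses open problems.

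## 2. Main results

### 2.1. Gradient Gibbs measures

Configurations are taken modulo additive constants. We write $\eta_{xy}=\phi_y-\phi_x$, $\nabla_i\phi_x=\eta_{x,x+e_i}$ and $\partial_x=\partial/\partial\phi_x$. A function is *local* if it depends on finitely many differences. Its gradient and Hessian are denoted by $D$ and $D^2$. The potential $U$ is a local $C^2$ function.

A *gradient Gibbs measure* (GGM) is a law $\mu$ under which the heights in any finite set, given the configuration outside it, have density proportional to $e^{-H}$. Only the terms of $H$ that involve these heights are kept. "Ergodic" includes translation invariance, and the *tilt* is $u=E(\nabla\phi_0)$. We call $\mu$ *tempered* if
$$
E\big(|DU|^2+|D^2U|\big)<\infty. \tag{2.1}
$$
This follows from $E\eta_{0,e_i}^2<\infty$ when $D^2U$ is bounded, and also for the potentials (1.1).

As in [5], we use test functions from $\mathcal D=\{\Delta g:g\in C_0^\infty(\mathbb R^d)\}$ and set
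$$
\phi_N(f)=\int f(x)\,\phi_{\lfloor Nx\rfloor}\,dx,\qquad \Phi_N(f)=N^{d/2-1}\phi_N(f).
$$
Let $g_N(x)$ be the average of $g$ over the cell $(x+[0,1)^d)/N$, and write $\Delta$ also for the lattice Laplacian. If the increments are stationary and square integrable, then
$$
\phi_N(\Delta g)=N^{2-d}(\Delta g_N,\phi)+O(1/N)\quad\text{in }L^2. \tag{2.2}
$$
Indeed, the two sets of coefficients both sum to zero and differ by $O(N^{-d-2})$ on $O(N^d)$ sites, where $\|\phi_x-\phi_0\|_2=O(N)$.

### 2.2. The Gaussian component

Call $F$ *admissible* if it is local, bounded and $C^2$, with $E(|DF|^2+|D^2F|)<\infty$. For $v\in\mathbb R^d$, put $Y_x=v\cdot x+F\circ\tau_x$ and define
$$
Q(v,F)=E\Big[D^2U(Y,Y)+\sum_y\partial_yY_0\,\partial_0Y_y\Big],\qquad a(v)=\inf_FQ(v,F). \tag{2.3}
$$
For any nonnegative quadratic form $a$ on $\mathbb R^d$, let
$$
G_a(f)=\sup_{g\in C_0^\infty}\Big[2(f,g)-\int a(\nabla g)\Big]=\int\frac{|\hat f(k)|^2}{a(k)}\,dk\in[0,\infty].
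$$
This is the variance of the GFF with stiffness $a$.

**Theorem 2.1 (Gaussian component).** *Let $\mu$ be a tempered ergodic GGM. Then (2.3) defines a nonnegative quadratic form $a$, and the following hold.*

1. *Let $\mathcal E\subset\mathcal D$ be a finite-dimensional space on which $G_a$ is finite. There are random linear functionals $\Gamma_N$ on $\mathcal E$ such that $R_N=\Phi_N-\Gamma_N$ obeys, for all $f,f'\in\mathcal E$,*
$$
E\,e^{i\Gamma_N(f)+iR_N(f')}-e^{-G_a(f)/2}\,E\,e^{iR_N(f')}\longrightarrow0. \tag{2.4}
$$
2. *If $G_a(f)=\infty$, then $E\,e^{is\Phi_N(f)}\to0$ for every $s\ne0$.*

**Corollary 2.2.** *Any subsequential limit in law of $\Phi_N$ on $\mathcal E$, under any deterministic centering, is the sum of a GFF with stiffness $a$ and an independent field. Moreover,*
$$\liminf_N\operatorname{Var}\Phi_N(f)\ge G_a(f).$$
*If $\operatorname{Var}\Phi_N(f)\to G_a(f)<\infty$, then $\Phi_N(f)-E\Phi_N(f)$ converges in law to $\mathcal N(0,G_a(f))$.*

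To state the consequence for (1.1), we recall the following facts from [5, Lemmas 3.1 and 3.2, Proposition 4.4, Corollary 5.8]. An ergodic GGM with tilt $u$ and square-integrable gradients extends to an ergodic law of pairs $(\eta,\kappa)$.

- Given $\eta$, the $\kappa_b$ are independent, with laws proportional to $e^{-\kappa\eta_b^2/2}\varrho(d\kappa)$.
- Given $\kappa$, the field is a Gaussian Gibbs measure for $\frac12\sum_b\kappa_b\eta_b^2$ with mean $\psi_u$. Here $\psi_v(x)=v\cdot(x+\chi(\kappa,x))$, and the increments of the corrector $\chi$ are $L^2$-limits of increments of local functions of $\kappa$.
- The conditional variance of $\Phi_N(f)$ tends in probability to $G_q(f)$, where $q(v)=E\sum_i\kappa_{0,e_i}\psi_v(e_i)^2$ is the homogenized conductance.

Let $C_N(f)=E(\Phi_N(f)\mid\kappa)$. Up to centering, this is the rescaled corrector.

**Theorem 2.3 (Corrector).** *In this setting, suppose that $\varrho$ is not a point mass. Then $a\le q$. If $u=0$, then $a=q$. If $u\ne0$, then $a(u)<q(u)$, and for $f\neq0$ every subsequential limit law of $C_N(f)$, under any centering, has a Gaussian convolution factor of variance $G_a(f)-G_q(f)>0$.*

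### 2.3. Non-Gaussian limits

Let $Z_{k,\alpha}$ be the Hermite process of order $k\ge1$ and index $\alpha\in(\frac12,1)$ [11, 21]. It lies in the $k$th Wiener chaos, so it is non-Gaussian for $k\ge2$. Put $\bar f(t)=\int f(t,y)\,dy$, the integral being over $y\in\mathbb R^{d-1}$.

**Theorem 2.4 (Scalar fields).** *Let $d\ge3$. There is a smooth, even, local function $W$ of $\Delta\phi$, bounded together with all its derivatives, for which*
$$U=\tfrac12\sum_i(\nabla_i\phi_0)^2+W$$
*has the following property. For every $u\in\mathbb R^d$, $k\ge1$ and $\alpha\in(\frac12,1)$, there are a tempered ergodic GGM with tilt $u$ and a constant $c>0$ such that*
$$
N^{1-\alpha}\phi_N(f)\ \Longrightarrow\ c\int\bar f\,dZ_{k,\alpha},\qquad f\in\mathcal D .
$$

The definition of a GGM applies unchanged to $\mathbb R^2$-valued fields. Let $\Sigma$ be the full-plane magnetization field of the critical Ising model. Camia, Garban and Newman [7] proved that it is the limit in law of $N^{-15/8}\sum_x\sigma_x\delta_{x/N}$ and that it is not Gaussian.

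**Theorem 2.5 (Vector fields).** *For $\phi:\mathbb Z^2\to\mathbb R^2$, there is a smooth local function $W$, bounded together with all its derivatives, such that $U=\frac12\sum_i|\nabla_i\phi_0|^2+W$ has a translation-invariant, tail-trivial, zero-tilt GGM with*
$$
N^{-7/8}\phi_N(\Delta g)\ \Longrightarrow\ c\,\Sigma(\operatorname{div}g),\qquad g\in C_0^\infty(\mathbb R^2,\mathbb R^2),
$$
*for some $c>0$. The limit is non-Gaussian for some $g$.*

**Remarks 2.6.**

(1) The form $a$ is the exact stiffness for uniformly convex $V$. In that case the stiffness is given by (2.3) with the last term replaced by $\sum_y(\partial_yF)^2$ [13, 17]. By Cauchy–Schwarz this is at least $a$, and Corollary 2.2 gives the reverse inequality.

(2) By Corollary 2.2, convergence to the GFF with stiffness $a$ can be verified on the two-point function alone.

(3) In Theorem 2.4, $W$ is unchanged when a linear function is added to $\phi$. The surface tension is therefore $\frac12|u|^2$ plus a constant. Thus analyticity and uniform convexity of the surface tension do not imply Gaussian fluctuations.

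(4) Both examples fluctuate more than the GFF, as Corollary 2.2 requires. In Theorem 2.4, the potential and the tilt do not even determine the fluctuation exponent.

## 3. Extracting the Gaussian component

### 3.1. Local shifts

Let $X=(X_x)$ be a family of local $C^1$ functions, all but finitely many of them zero. Define
$$
X\cdot\partial=\sum_xX_x\partial_x,\qquad X^*=\sum_x(X_x\partial_xH-\partial_xX_x).
$$
The Gibbs property and the divergence theorem give
$$
E(GX^*)=E(X\cdot\partial G) \tag{3.1}
$$
for every local $C^1$ function $G$ such that $GX_x$, $GX^*$ and $X\cdot\partial G$ are integrable. If the components of $X$ and $X'$ are $C^2$, direct differentiation gives
$$
X\cdot\partial(X'^*)=\sum_{x,y}\big[X_xX'_y\,\partial_x\partial_yH+\partial_yX_x\,\partial_xX'_y\big]+Z^*,\qquad Z_y=X\cdot\partial X'_y. \tag{3.2}
$$

Fix a vector $F=(F_1,\dots,F_d)$ of admissible functions and write $a_F(v)=Q(v,v\cdot F)$. For $g\in C_0^\infty$, set
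$$
X^g_x=N^{1-d/2}g(x/N)+N^{-d/2}\,\nabla g(x/N)\cdot F\circ\tau_x,\qquad S_N(g)=(X^g)^*. \tag{3.3}
$$
Let $A_F(g,g')$ be the symmetric bilinear form with $A_F(g,g)=\int a_F(\nabla g)$.

**Lemma 3.1.** *As $N\to\infty$,*
$$
X^g\cdot\partial\Phi_N(f)\to(g,f)\ \text{ uniformly},\qquad X^g\cdot\partial S_N(g')\to A_F(g,g')\ \text{ in }L^1.
$$
*In particular, $E\,S_N(g)^2\to A_F(g,g)$.*

*Proof.* The first term of (3.3) contributes a Riemann sum for $(g,f)$ to the first expression. The second term contributes $O(1/N)$.

For the second limit we use (3.2). Local functions are invariant under the addition of constants. Hence $D^2(U\circ\tau_z)(X,X')$ involves only differences of $X$ and of $X'$, and
$$Z_y=\sum_x(X_x-X_y)\,\partial_xX'_y.$$
For $y$ within bounded distance of $z$,
$$
X^g_y-X^g_z=N^{-d/2}\Big[\nabla g(z/N)\cdot\big(y-z+F\circ\tau_y-F\circ\tau_z\big)+O(1/N)\Big].
$$
Up to an error $O(1/N)$ in $L^1$, each of the three terms of (3.2) therefore has the form
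$$
N^{-d}\sum_z\sum_{i,j}\frac{\partial g}{\partial x_i}(z/N)\,\frac{\partial g'}{\partial x_j}(z/N)\,K_{ij}\circ\tau_z .
$$
The local functions $K_{ij}$ are integrable by (2.1) and admissibility. By the $L^1$ ergodic theorem, each may be replaced by its mean.

The first two terms of (3.2) give the two terms of (2.3). For the third, $K_{ij}$ is of the form $\tilde Z^*$ with $\tilde Z$ supported at the origin, and so has mean zero by (3.1). The last claim is (3.1) with $G=S_N(g)$. ∎

### 3.2. Proof of the decomposition

*Proof of Theorem 2.1.* By Lemma 3.1, $\int a_F(\nabla g)\ge0$ for all $g$. Plancherel's theorem then gives $a_F\ge0$. Hence $Q(v,F)\ge0$ for $v\ne0$, and by continuity also for $v=0$.

So $Q$ is a nonnegative quadratic form in the pair $(v,F)$, and $a(v)$ is the squared distance from $(v,0)$ to the subspace $\{(0,F)\}$. It is therefore a nonnegative quadratic form. Orthogonal projection is linear, so near-minimizers for $v=e_1,\dots,e_d$ yield vectors $F^{(n)}$ with $a_{F^{(n)}}\to a$.

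Now apply (3.1) to $G=\exp\{iS_N(g')+i\Phi_N(f)\}$. Lemma 3.1 gives
$$
E\big(S_N(g)\,G\big)=i\big[A_F(g,g')+(g,f)\big]\,E(G)+o(1). \tag{3.4}
$$
By linearity, the error is uniform on bounded subsets of finite-dimensional spaces of test functions.

Taking $g'=0$ and using Cauchy–Schwarz, we get
$$
|s\,(g,f)|\,\limsup_N|E\,e^{is\Phi_N(f)}|\le A_F(g,g)^{1/2}.
$$
Optimizing over $F$ and $g$ proves part 2.

For part 1 we may assume $\mathcal E\ne\{0\}$. Then $a\ne0$, and since $a_F\ge a$, the form $A_F$ is positive definite on $C_0^\infty$. Given a finite-dimensional space $\mathcal G\subset C_0^\infty$, define $\pi:\mathcal E\to\mathcal G$ by
$$A_F(\pi f,g)=(f,g)\quad\text{for all }g\in\mathcal G.$$
Put $\Gamma_N(f)=S_N(\pi f)$ and
$$
G_{F,\mathcal G}(f)=A_F(\pi f,\pi f)=\max_{g\in\mathcal G}\big[2(f,g)-A_F(g,g)\big].
$$
Consider $h_N(s)=E\exp\{is\Gamma_N(f)+iR_N(f')\}$. Use (3.4) with $g=\pi f$, with $g'=s\pi f-\pi f'$ and with $f'$ in place of $f$. The terms involving $f'$ cancel, so
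$$
h_N'(s)=-s\,G_{F,\mathcal G}(f)\,h_N(s)+o(1),\qquad 0\le s\le1.
$$
Integrating gives (2.4) with $G_{F,\mathcal G}$ in place of $G_a$, uniformly on bounded sets of $f,f'$.

Finally, $G_{F,\mathcal G}\le G_a$. Choose increasing spaces $\mathcal G_n$ whose union contains maximizing sequences for $G_a(f)$, for a dense set of $f\in\mathcal E$. Then $G_{F^{(n)},\mathcal G_n}\to G_a$ on $\mathcal E$. Letting $n$ grow sufficiently slowly with $N$ proves (2.4). ∎

*Proof of Corollary 2.2.* Take $f'=f$ in (2.4). Along a subsequence on which the centered $\Phi_N$ converges in law, the characteristic function of the centered $R_N$ has a continuous limit. Lévy's continuity theorem gives the decomposition.

If the variances are bounded along a subsequence, the mean-centered variables are tight and uniformly integrable. By part 2, $G_a(f)<\infty$. By Fatou's lemma, the lower limit of the variances is at least $G_a(f)$ plus the variance of the limiting remainder. Both remaining claims follow. ∎

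### 3.3. The corrector

*Proof of Theorem 2.3.* Define $X=X^g$ by (3.3), but with $F$ a vector of bounded local functions of $\kappa$. Put
$$\tilde S=\sum_b\kappa_b\eta_b\nabla_bX.$$
Integration by parts given $\kappa$ yields $E(G\tilde S)=E(X\cdot\partial G)$. In particular,
$$
E\tilde S^2\to\int q_F(\nabla g),\qquad q_F(v)=E\sum_i\kappa_{0,e_i}\big(v_i+\nabla_i(v\cdot F)\big)^2,
$$
where $\nabla_iF=F\circ\tau_{e_i}-F$.

The function $\bar F=E(F\mid\eta)$ is local and bounded. Its first and second derivatives are $O(|\eta|)$ and $O(1+|\eta|^2)$, so it is admissible. Testing against functions of $\eta$ shows that $E(\tilde S\mid\eta)$ equals $S_N(g)$ built from $\bar F$. Lemma 3.1 therefore gives
$$
\lim_N E\big[E(\tilde S\mid\eta)^2\big]\ge\int a(\nabla g). \tag{3.5}
$$

We next bound from below the variance lost in this conditioning. For $w\in C_0^\infty$, let
$$
T=N^{-d/2}\sum_x\sum_iw(x/N)\big[\kappa_{x,x+e_i}-E(\kappa_{x,x+e_i}\mid\eta)\big].
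$$
Then $E(T\mid\eta)=0$. By conditional independence, $\limsup ET^2\le K\int w^2$ with $K=K(\varrho,d)$.

The derivative of $E(\kappa_b\mid\eta_b)$ is $-\gamma(\eta_b)$, where $\gamma(\eta_b)=\eta_b\operatorname{Var}(\kappa_b\mid\eta_b)$. Hence
$$
E(\tilde ST)=E(X\cdot\partial T)\to\int w\,\ell_F(\nabla g),\qquad
\ell_F(v)=E\sum_i\gamma(\eta_{0,e_i})\big(v_i+\nabla_i(v\cdot F)\big).
$$
Choose $w=\ell_F(\nabla g)$ and apply Cauchy–Schwarz to $\tilde S-E(\tilde S\mid\eta)$ and $T$. With (3.5), this gives
$$
\int a(\nabla g)\le\int\big[q_F(\nabla g)-K^{-1}\ell_F(\nabla g)^2\big].
$$
Since $g$ is arbitrary, $a\le q_F-K^{-1}\ell_F^2$. Letting the increments of $F$ tend to those of $\chi$ in $L^2$, we obtain
$$
a\le q-K^{-1}\ell^2,\qquad \ell(v)=E\sum_i\gamma(\eta_{0,e_i})\,\psi_v(e_i).
$$

The function $\gamma$ is odd and is strictly positive on $(0,\infty)$. Given $\kappa$, the variable $\eta_{0,e_i}$ is Gaussian with mean $\psi_u(e_i)$. So $E(\gamma(\eta_{0,e_i})\mid\kappa)$ has the same sign as $\psi_u(e_i)$. Since $E\psi_u(e_i)=u_i$, we get $\ell(u)>0$ when $u\ne0$. In that case $1/a>1/q$ on an open cone, and so $G_a(f)>G_q(f)$ for $f\ne0$.

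Finally, conditioning on $\kappa$ gives
$$
E\,e^{is\Phi_N(f)}=e^{-s^2G_q(f)/2}\,E\,e^{isC_N(f)}+o(1).
$$
Comparison with Theorem 2.1 yields the Gaussian factor. If $u=0$, then $C_N=0$, so Corollary 2.2 gives $G_a\le G_q$. Together with $a\le q$, this forces $a=q$. ∎

## 4. A scalar field with non-Gaussian limits

The construction has three steps. We first choose a potential under which the field marks a sparse set of sites, each carrying a hidden sign. We then show that the signs order within the *layers* $\{x_1=j\}$. Since each layer can be flipped without changing the energy, the resulting layer signs can be prescribed at will.

### 4.1. The potential and its symmetries

In this section $|\cdot|$ is the sup norm on $\mathbb Z^d$. Write $\xi=\Delta\phi$ and $\zeta=\Delta^2\phi$. Let $A=\{z:3\le|z|\le12\}$ and fix distinct positive integers $n_z$, $z\in A$. Let $\beta:\mathbb R\to[0,1]$ be smooth, positive exactly on $(0,1)$, and equal to $1$ on $[\delta,1-\delta]$. Define
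$$
\theta_x=\prod_{z\in A}\beta\big(|\zeta_{x+z}|-n_z\big),\qquad t_x^\pm=\theta_x\,\beta(\pm\xi_x),\qquad t_x=t_x^++t_x^-,
$$
and
$$
W=\frac J2\sum_{y\in\mathcal N}\big(t_0^+t_y^-+t_0^-t_y^+\big),\qquad \mathcal N=\{y:y_1=0,\ 0<|y|\le2\ell\}.
$$
The constants $\ell$, $J$ and $\delta\le\frac14$ will be chosen in this order. The function $W$ has the regularity and evenness claimed in Theorem 2.4.

Call $x$ *marked* if $t_x>0$, and *full* if $t_x=1$. Put
$$
b_x=-\frac{\xi_x}{2d}\,1_{\{t_x>0\}},\qquad \phi=\phi^\circ+b.
$$
Thus $\phi^\circ$ replaces each marked height by the average of its neighbors. To *flip* a marked site is to replace $b_x$ by $-b_x$.

**Lemma 4.1.** *Distinct marked sites are at distance at least $15$. Flipping any set of marked sites preserves $\phi^\circ$ and every $t_y$. Among marked sites, it changes $\xi$ only by reversing its sign at the flipped ones.*

*Proof.* Let $0<|v|\le14$. The cubes of radius $12$ about $0$ and $v$ share at least $11^d>2\cdot5^d$ points. So there is $z\in A$ with $z-v\in A$. Since $n_z\ne n_{z-v}$, the numbers $\theta_x$ and $\theta_{x+v}$ cannot both be positive.

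A flip changes $\zeta$ only within distance $2$. If $x$ is marked, $x+A$ is at distance at least $3$ from every marked site. Hence $\theta_x$ and $|\xi_x|$ are preserved.

An unmarked site within distance $14$ of a marked one has $\theta=0$ before and after, by the first paragraph. At every other site, $\theta$ and $\xi$ are untouched. ∎

The quadratic energy of the edges at a marked site $x$ equals that of $\phi^\circ$ plus $d\,b_x^2$, so it is invariant under flips. In finite volume, flips also preserve Lebesgue measure. Indeed, once the marked set is specified, they are affine involutions that preserve this specification. Each term $W\circ\tau_x$ is invariant when all marked sites of a layer are flipped together.

For $I\subset\mathbb Z$, let $\Theta_I$ flip all marked sites in the layers $j\in I$.

**Lemma 4.2.** *The map $\Theta_I$ sends GGMs to GGMs.*

*Proof.* Fix a finite set $\Lambda$, and let $\Lambda'$ be its $15$-neighborhood. Write $\Theta_I=\Theta^{\rm out}\Theta^{\rm in}$, where $\Theta^{\rm in}$ performs the flips in $\Lambda'$ and $\Theta^{\rm out}$ performs the others. These two involutions commute.

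The map $\Theta^{\rm in}$ preserves Lebesgue measure on the heights in $\Lambda'$, with the other heights fixed. After it is applied, the conditional density in $\Lambda$ is therefore proportional to $e^{-H\circ\Theta^{\rm in}}$.

The map $\Theta^{\rm out}$ neither depends on nor changes the heights in $\Lambda$. After it is applied as well, the conditional density is proportional to $e^{-H\circ\Theta_I}$. By the invariances above, $H\circ\Theta_I$ and $H$ assign the same energy difference to configurations that agree off $\Lambda$. ∎

### 4.2. Order within the layers

By the ergodic theorem, under any translation-invariant law the averages of $b$ over large boxes in layer $j$ have a limit $m_j$. This limit is tail measurable.

**Proposition 4.3.** *For suitable $\ell,J,\delta$, there is an ergodic zero-tilt GGM $\mu$ with square-integrable gradients and $E|m_0|>0$.*

*Proof.* We work first with the Gibbs measure $\mu_L$ on a large torus whose side is divisible by $\ell$.

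*Step 1: the hidden Ising model.* Given the configuration up to flips, the signs $\sigma_x=\operatorname{sign}\xi_x$ at marked sites have weight
$$
\exp\Big\{-J\sum_{\{x,y\}:\,y-x\in\mathcal N}t_xt_y\,1_{\{\sigma_x\ne\sigma_y\}}\Big\}.
$$
Let $Z(t)$ be the average of this weight over uniform signs. The law of $t=(t_x)$ under $\mu_L$ is then the same as under $\tilde\mu_L$, the Gaussian free field reweighted by $Z(t)$.

In the random-cluster representation of this ferromagnet [15], a bond between two full sites is closed with probability at most $2e^{-J}$, conditionally on all other bonds.

The function $Z$ is nonincreasing in each $t_x$. We claim that, for $J\ge J_0(\ell)$,
$$
Z(t+1_x)\ge c_0Z(t)\quad\text{if }t_x=0\text{ and }t_y\in\{0,1\}\text{ for all }y\in x+\mathcal N, \tag{4.1}
$$
where $c_0>0$ depends only on $d$.

The ratio in (4.1) is at least half the probability that all full sites in $x+\mathcal N$ have the same sign. Cover $x+\mathcal N$ by $2^{d-1}$ cubes of diameter $2\ell$. For large $J$, all bonds between full sites in a common cube are open with probability at least $\frac12$. These sites then lie in at most $2^{d-1}$ clusters, whose signs agree with probability at least $2^{-2^{d-1}}$. This proves (4.1).

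*Step 2: full sites are abundant.* Call $z$ *irregular* if $|\xi_z|$ or $|\zeta_z|$ is within $\delta$ of an integer in $[0,\max_An_z+1]$. If no site within distance $12$ of $y$ is irregular, then $t_y\in\{0,1\}$.

Take $\ell$ divisible by $30$ and partition layer $0$ into blocks of side $\ell$. A block is *empty* if it contains no full site. It is *clean* if there is no irregular site within distance $2\ell+40$ of it.

Fix $n$ blocks and let $\mathcal C$ be the event that all of them are clean. Take a point $x\in(30\mathbb Z)^d$ in one of these blocks. Condition on the heights outside the cube $B$ of radius $13$ about $x$, assuming that they are compatible with $\mathcal C$.

Under the Gaussian measure, $\xi|_B$ is then a centered nondegenerate Gaussian vector whose law does not depend on the conditioning. The variables $\xi_x$ and $\zeta_{x+z}$, $z\in A$, are linearly independent functions of $\xi|_B$. Hence $t_x=1$ has conditional Gaussian probability at least some $p_0=p_0(d)>0$.

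Only boundedly many of the variables $\xi_z,\zeta_z$ depend on the heights in $B$, and each of them has conditional variance bounded below. So $\mathcal C$ fails with conditional Gaussian probability at most $C(d)\delta$. We take $\delta$ small enough that this is at most $p_0/2$.

Let $t^\circ$ be $t$ with its entries within distance $27$ of $x$ set to zero. It does not depend on the heights in $B$. We always have $Z(t)\le Z(t^\circ)$. On $\mathcal C$, repeated use of (4.1) gives $Z(t)\ge c_0^{55^d}Z(t^\circ)$. Therefore
$$
\tilde\mu_L\big(t_x=1\,\big|\,\mathcal C,\ \phi|_{B^c}\big)\ge p:=\tfrac12p_0\,c_0^{55^d}.
$$
The constant $p$ does not depend on $\ell$, $J$ or $\delta$.

The values of $t$ at the other points of $(30\mathbb Z)^d$ are determined by $\phi|_{B^c}$. It follows that the $n$ blocks are all clean and empty with $\tilde\mu_L$-probability at most
$$(1-p)^{n(\ell/30)^{d-1}}.$$
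Given $\epsilon>0$, choose $\ell$ so that this is at most $\epsilon^n$. Then fix $J\ge J_0(\ell)$ with $e^{-J}\le\epsilon$.

It remains to treat blocks that are not clean. Under $\tilde\mu_L$, the conditional density of one height given all the others is bounded by a constant depending on $\ell$ and $J$. Both $\xi_z$ and $\zeta_z$ depend on $\phi_z$ with a nonzero coefficient. So $z$ is irregular with conditional probability at most $C(\ell,J)\delta$.

Among any $n$ blocks we can select $n/C(d)$ whose $(2\ell+40)$-neighborhoods are at mutual distance at least $3$. For small $\delta$, the probability that none of the $n$ blocks is clean is thus at most $\epsilon^n$.

If $n$ blocks are empty, then at least half of them are clean or at least half are not. Emptiness depends only on $t$, so
$$
\mu_L(n\text{ given blocks are empty})\le(4\sqrt\epsilon)^n. \tag{4.2}
$$

*Step 3: long-range order.* Select one full site in each nonempty block. Call an edge between adjacent blocks open if both are nonempty and their selected sites are joined by an open bond.

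By (4.2) and Step 1, any $n$ given edges are all closed with probability at most $(\epsilon')^n$, where $\epsilon'\to0$ as $\epsilon\to0$. The layer has dimension at least two. For small $\epsilon$, the Peierls argument therefore connects any two fixed blocks with probability at least $\frac12$, once the torus is large.

Given the configuration up to flips, $b_xb_y$ has mean $|b_x||b_y|$ times the probability that $x$ and $y$ are connected. Also, $|b|$ is bounded below on full sites. Hence there is $c_1>0$ such that any two blocks $B_1,B_2$ satisfy
$$
E\Big[\sum_{x\in B_1}b_x\sum_{y\in B_2}b_y\Big]\ge c_1. \tag{4.3}
$$

*Step 4: infinite volume.* Integration by parts on the torus gives $E\sum_x\phi_x\partial_xH=L^d-1$. Since $W$ has bounded derivatives, this implies
$$E|\nabla\phi_0|^2\le1+C\big(E|\nabla\phi_0|^2\big)^{1/2}.$$
So $\mu_L$ has a weak subsequential limit, which is a translation-invariant GGM with square-integrable gradients.

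The discontinuity set of $b$ is Lebesgue null, so (4.3) passes to the limit and gives $Em_0^2>0$. The ergodic components of the limit are GGMs [12]. Choose one with square-integrable gradients and $E|m_0|>0$.

Adding a linear function to $\phi$ preserves the Gibbs property and does not change $b$. We may therefore subtract the tilt. ∎

### 4.3. Scaling limit

*Proof of Theorem 2.4.* By (2.2) and the last observation, it suffices to treat $u=0$. Sample $\phi$ from the measure $\mu$ of Proposition 4.3. Let $\varsigma_j=\operatorname{sign}m_j$, with $\varsigma_j=1$ if $m_j=0$.

For a stationary mixing sequence $s=(s_j)$ of signs, independent of $\phi$, define
$$
\phi^s_x=\phi^\circ_x+s_{x_1}\varsigma_{x_1}b_x.
$$
The law of $\phi^s$ is a GGM. To see this, condition on $s$ and on the tail $\sigma$-field of $\phi$, and apply Lemma 4.2.

This GGM has square-integrable gradients and zero tilt. It is also ergodic. An invariant function of $(\phi,s)$ depends on $\phi$ only through the $\sigma$-field of events invariant under translations within the layers. On that $\sigma$-field $\tau_{e_1}$ acts ergodically, and the product of an ergodic system with a mixing one is ergodic.

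*Step 1: $\phi^\circ$ is negligible.* Temporarily let the $s_j$ be i.i.d. uniform. Let $f=\Delta g$ and $v=g_N$. The derivative of $H$ in the direction $v$ is
$$
v\cdot\partial H=-(\Delta v,\phi^s)+(\Delta v,P)+(\Delta^2v,P'),
$$
where $P_x$ and $P'_x$ are the partial derivatives of $\sum_yW\circ\tau_y$ with respect to $\xi_x$ and $\zeta_x$, evaluated at $\phi^s$. Both are bounded, and
$$
P_x=J\theta_x\sum_{y\in x+\mathcal N}\big[\beta'(\xi_x)\,t_y^--\beta'(-\xi_x)\,t_y^+\big].
$$
Thus $P_x$ vanishes at unmarked sites. It changes sign when the layer of $x$ is flipped, and it is unaffected by flips of other layers.

Given $\phi$, both $(\Delta v,P)$ and $(\Delta v,\phi^s-\phi^\circ)$ are therefore sums of $O(N)$ independent centered terms, each of size $O(N^{d-3})$. Their $L^2$-norms are $O(N^{d-5/2})$.

Also, $(\Delta^2v,P')=O(N^{d-4})$, and (3.1) gives
$$E(v\cdot\partial H)^2\le C\|\nabla v\|_2^2=O(N^{d-2}).$$
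Since $d\ge3$, we conclude that $\|(\Delta v,\phi^\circ)\|_2=O(N^{d-5/2})$. By (2.2),
$$
\|\phi^\circ_N(f)\|_2=O(N^{-1/2}). \tag{4.4}
$$
This bound does not involve $s$, so it holds for every choice of signs.

*Step 2: the layer signs dominate.* Now suppose that $Es_0=0$ and that $r(j)=Es_0s_j\sim c\,|j|^{2\alpha-2}$ with $c>0$. The mean ergodic theorem within each layer gives
$$
\phi^s_N(f)-\phi_N^\circ(f)=\frac1N\sum_{|j|\le CN}s_j\big[\bar f(j/N)\,|m_j|+e_{j,N}\big],\qquad\sup_jEe_{j,N}^2\to0,
$$
where the $e_{j,N}$ are independent of $s$. Since $\sum_{|j|,|j'|\le CN}|r(j-j')|=O(N^{2\alpha})$, the terms $e_{j,N}$ contribute $o(N^{\alpha-1})$ in $L^2$.

Let $m=E|m_0|>0$. The sequence $(|m_j|-m)$ is ergodic and centered, so its spectral measure $\nu$ has no atom at $0$. We have
$$
E\Big[\sum_js_j(|m_j|-m)\bar f(j/N)\Big]^2=\int\nu(d\lambda)\sum_{j,j'}r(j-j')\,e^{i\lambda(j-j')}\,\bar f(j/N)\bar f(j'/N).
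$$
The inner sum is $O(N^{2\alpha})$ uniformly in $\lambda$. For $\lambda\ne0$ it is $o(N^{2\alpha})$, by the asymptotics of $r$ and summation by parts. Dominated convergence, (4.4) and $\alpha>\frac12$ now give
$$
N^{1-\alpha}\phi^s_N(f)-m\,N^{-\alpha}\sum_js_j\bar f(j/N)\longrightarrow0\quad\text{in }L^2. \tag{4.5}
$$

*Step 3: choice of the signs.* By the Hobby–Rice theorem [14], there is a step function $h:\mathbb R\to\{\pm1\}$, with at most $k$ jumps, that is orthogonal in Gaussian $L^2$ to all polynomials of degree less than $k$. It is not orthogonal to a polynomial whose simple zeros are its jump points. So its Hermite rank is exactly $k$.

Let $s_j=h(\mathsf X_j)$, where $\mathsf X$ is a stationary standard Gaussian sequence with covariance asymptotic to a positive multiple of $|j|^{(2\alpha-2)/k}$. Then $s$ is mixing and $r$ has the asymptotics required in Step 2.

The theorem of Dobrushin–Major [11] and Taqqu [21] states that $N^{-\alpha}\sum_{j\le Nt}s_j$ converges in law, as a process, to a nonzero multiple of $Z_{k,\alpha}(t)$. Replacing $h$ by $-h$ if necessary makes this multiple positive. Summation by parts in (4.5) completes the proof. ∎

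## 5. An elastic field with an Ising limit

Let $\nabla_i^*$ be the adjoint of $\nabla_i$. For $\phi=(\phi^1,\phi^2)$, define the dilatation $\xi$ and the rotation $\omega$ by
$$
(\xi,\omega)=M\phi:=\big(\nabla_1\phi^1+\nabla_2\phi^2,\ \nabla_2^*\phi^1-\nabla_1^*\phi^2\big).
$$
Then $M^*M=MM^*=-\Delta$. So $\frac12\sum|\nabla\phi|^2$ and $\frac12\sum(\xi^2+\omega^2)$ assign the same energy differences to local changes of $\phi$. We will choose $W$ to make $\xi$ a noisy image of the critical Ising model.

### 5.1. The potential

Place Ising spins $\sigma_e$ on the edges of $\mathbb Z^2$. Label the four edges at a vertex cyclically by $i=1,\dots,4$, in the order east, north, west, south. The product over vertices of
$$
B(\sigma)=\exp\{\beta_c(\sigma_1\sigma_2+\sigma_2\sigma_3+\sigma_3\sigma_4+\sigma_4\sigma_1)\}
$$
is the weight of the critical Ising model on the medial lattice, which is again a square lattice.

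**Lemma 5.1.** *There are smooth positive functions $p_i(\cdot,\pm1)$, constant outside a compact set, such that for every $\sigma\in\{\pm1\}^4$,*
$$
\int\prod_{i=1}^4p_i(\xi,\sigma_i)\,e^{-\xi^2/2}d\xi=B(\sigma),\qquad
\int\xi\prod_{i=1}^4p_i(\xi,\sigma_i)\,e^{-\xi^2/2}d\xi=B(\sigma)\sum_i\sigma_i.
$$

*Proof.* Choose $32$ nonzero smooth bumps $h_{\sigma,\pm}\ge0$ with disjoint supports, with $h_{\sigma,\pm}$ supported in $\pm(5,\infty)$. Set
$$
p_i(\cdot,s)=\delta+\sum_{\sigma:\,\sigma_i=s}\big(c_{\sigma,+}h_{\sigma,+}+c_{\sigma,-}h_{\sigma,-}\big).
$$
For $\delta=0$, the product in the lemma equals $c_{\sigma,+}^4h_{\sigma,+}^4+c_{\sigma,-}^4h_{\sigma,-}^4$. The two equations for $\sigma$ then form an invertible linear system for $c_{\sigma,\pm}^4$. Its solution is positive because $|\sum_i\sigma_i|<5$. The implicit function theorem provides a positive solution for small $\delta>0$. ∎

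Define
$$
W=-\log\sum_{s=\pm1}p_1(\xi_0,s)\,p_3(\xi_{e_1},s)-\log\sum_{s=\pm1}p_2(\xi_0,s)\,p_4(\xi_{e_2},s).
$$

Sample $\sigma$ from the critical Ising measure. Given $\sigma$, sample the $\xi_x$ independently, with densities proportional to $e^{-\xi^2/2}\prod_ip_i(\xi,\sigma_i)$, using the four spins at $x$. Let $\omega$ be an independent standard white noise.

By Lemma 5.1, $(\sigma,\xi)$ is a Gibbs measure for the product of these weights. Summing out $\sigma$ shows that the law $\nu$ of $y=(\xi,\omega)$ is Gibbs for
$$
K(y)=\sum_x\big[\tfrac12\xi_x^2+\tfrac12\omega_x^2+W\circ\tau_x\big].
$$
The measure $\nu$ is stationary and centered. It is tail trivial, being a finite-range factor of the product of the tail-trivial Ising measure and an i.i.d. field.

### 5.2. Proof of Theorem 2.5

*The Gibbs measure.* Define $\nabla\phi=\nabla(-\Delta)^{-1}M^*y$. The Fourier multiplier is bounded, and it is continuous away from the origin. The spectral measure of $y$ has no atom at the origin. So $\nabla\phi$ is a well-defined stationary, centered, curl-free field in $L^2$, and $M\phi=y$.

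Approximating the multiplier by its Fejér means shows that, for finitely supported $v$, replacing $y$ by $y+Mv$ replaces $\phi$ by $\phi+v$ almost surely. Since $K(y+Mv)-K(y)=H(\phi+v)-H(\phi)$, we get
$$
E\,G(\phi-v)=E\big[G(\phi)\,e^{H(\phi)-H(\phi+v)}\big]
$$
for bounded measurable $G$. Hence the conditional law in a finite set, multiplied by $e^H$, is invariant under translations of the heights. It is thus a multiple of Lebesgue measure, and the law of $\phi$ is a GGM.

*Tail triviality.* The Hessian of $K$ is bounded. So shifting $\nu$ by a finitely supported $h$ costs relative entropy at most $C\|h\|_2^2$, and changes $\nu$ by at most $C\|h\|_2$ in total variation. Approximating an indicator by bounded continuous local functions, we deduce that
$$
\nu\big(\mathcal A\,\triangle\,(\mathcal A+h)\big)\to0\quad\text{as }\|h\|_2\to0 \tag{5.1}
$$
for every event $\mathcal A$.

A tail event of $\nabla\phi$, viewed as an event for $y$, is almost surely invariant under all shifts $Mv$. These shifts are dense in $\ell^2$, because $M^*$ is injective. By (5.1) and quasi-invariance, the event is almost surely invariant under every finitely supported shift of $y$. The conditional laws of $\nu$ in finite sets are equivalent to Lebesgue measure, so the event agrees almost surely with a tail event of $y$. It is therefore trivial.

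*Scaling limit.* By (2.2),
$$
\phi_N(\Delta g)=-(Mg_N,y)+O(1/N)\quad\text{in }L^2.
$$
We have $\|Mg_N\|_2=O(1)$. So the contributions of $\omega$ and of $\xi-E(\xi\mid\sigma)$ are $O(1)$ in $L^2$. By Lemma 5.1, $E(\xi_x\mid\sigma)=\sum_{e\ni x}\sigma_e$. Identifying edges with their midpoints, we obtain
$$
\phi_N(\Delta g)=-\frac2N\sum_e\sigma_e\,(\operatorname{div}g)(e/N)+O(1)\quad\text{in }L^2.
$$
The convergence now follows from [7, I, Theorem 1.2] and the symmetry $\Sigma\to-\Sigma$.

*The limit is not Gaussian.* Every mean-zero function in $C_0^\infty$ is the divergence of a field in $C_0^\infty$. If $\Sigma(\operatorname{div}g)$ were Gaussian for all $g$, then $\Sigma(h)-\Sigma(h(\cdot-z))$ would be Gaussian for all $h\in C_0^\infty$ and $z\in\mathbb R^2$.

As $|z|\to\infty$, the two terms become independent. This follows from the decay of the two-point function and Newman's inequality for associated variables [18]. Cramér's decomposition theorem would then make every $\Sigma(h)$ Gaussian, contrary to [7]. ∎

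## 6. Discussion and open problems

For the potentials (1.1), the question raised in [5] is whether the corrector has a Gaussian limit. Theorem 2.3 identifies a Gaussian part of it, and Corollary 2.2 shows that the single estimate
$$\limsup_N\operatorname{Var}\Phi_N(f)\le G_a(f)<\infty$$
would give a positive answer. We have not proved this estimate. By Theorem 2.4, it cannot follow from ergodicity, smoothness, coercivity and regularity of the surface tension alone. A proof would have to use more of the structure of (1.1).

The measures in Theorem 2.4 are ergodic, as in the hypotheses of [5, 6], but they are not tail trivial, since the layer signs are tail variables. The measure in Theorem 2.5 is tail trivial, but its construction needs two components. We do not know whether a scalar field with a smooth coercive potential can have a tail-trivial, translation-invariant phase with a non-Gaussian limit. For scalar fields in $d=2$, the question is open even without tail triviality.

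Finally, the form $a$ may depend on the phase, and we have only shown that it is nonnegative. In $d=2$, Theorem 2.1 shows that a degenerate $a$ rules out tightness at the free-field scale. It would be interesting to know whether this can happen for a nearest-neighbor potential.
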